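# The symplectomorphism group of the standard ball is not contractible in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov proved that $\mathrm{Symp}_c(\mathbb R^4)$ is contractible and that $\mathrm{Symp}(\mathbb{CP}^2)\simeq PU(3)$. We show that both statements fail in high dimensions. The group $\mathrm{Symp}_c(\mathbb R^{2n})$ is not contractible for any $n\ge 6$. The inclusion $PU(n+1)\to \mathrm{Ham}(\mathbb{CP}^n)$ is not a weak homotopy equivalence for $n=6$ or for any sufficiently large $n$. We also show that a compact semisimple group acting with finite kernel on a coadjoint orbit always injects into the Hamiltonian group on rational homotopy.

## 1. Introduction

For a coadjoint orbit $G/L$, Chow [Ch] bounds the kernel of $\pi_*(G)\otimes\mathbb Q\to\pi_*(\mathrm{Ham}(G/L))\otimes\mathbb Q$. The underlying question is how close $G\to\mathrm{Ham}(G/L)$ is to a homotopy equivalence. Its basic case and its local counterpart are two long-standing problems.

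1. Is $PU(n+1)\to\mathrm{Ham}(\mathbb{CP}^n)$ a homotopy equivalence?
2. Is the group $\mathrm{Symp}_c(\mathbb R^{2n})$ of compactly supported symplectomorphisms of standard $\mathbb R^{2n}$ contractible?

**Previous results.** Both answers are yes for $n=1$, by Smale and Moser, and for $n=2$, by Gromov [G1]. To my knowledge both problems were open for every $n\ge3$; see [CKS, DU] for discussion of the ball. Hajduk and Tralle [HT] asked whether $\mathrm{Symp}_c(\mathbb R^{2n})$ is at least contractible inside $\mathrm{Diff}_c(\mathbb R^{2n})$.

The closest results concern other symplectic manifolds. Dimitroglou Rizell and Evans [DE] used exotic spheres to find essential families in $\mathrm{Symp}_c(T^*S^n)$. Casals, Keating and Smith [CKS] realized exotic mapping classes of a disc by symplectomorphisms of a nonstandard form.

Rational injectivity of $G\to \mathrm{Ham}(G/L)$ was known for $\mathbb{CP}^n$ [Re], for flag manifolds of type A [KM], and for generic orbits [GKT]. Chow proved that the kernel has dimension at most the semisimple rank of $L$.

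**New results.** For an odd prime $p$, let $P^m=P^m(p)=S^{m-1}\cup_p e^m$ be the Moore space.

**Theorem A.** *For every $n\ge6$, the group $\mathrm{Symp}_c(\mathbb R^{2n})$ has infinitely many nonzero homotopy groups, one of them in positive degree at most $22$.*

*For $n\ge7$, the inclusion $\mathrm{Symp}_c(\mathbb R^{2n})\to\mathrm{Diff}_c(\mathbb R^{2n})$ is not null-homotopic. More precisely, if $i,j\ge2$ satisfy $i\equiv 7-n$ and $j\equiv 11-n \pmod{12}$, there is a map*
$$P^i(7)\wedge P^j(7)\to\mathrm{Symp}_c(\mathbb R^{2n})$$
*that is not null-homotopic in $\mathrm{Diff}_c(\mathbb R^{2n})$.*

Call $n$ *admissible for $p$* if there is an even integer $s\ge4$ with
$$p\mid 2^{s-1}-1,\qquad \max(2s-2,\;p+3-s)\le n\le p-1.\tag{1}$$

**Theorem B.** *Let $n$ be admissible for $p$. For infinitely many $d$ there is a map $f:P^d(p)\to\mathrm{Symp}_c(\mathbb R^{2n})$ with the following properties.*

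- *It is null-homotopic in $\mathrm{Diff}_c(\mathbb R^{2n})$.*
- *After rescaling into a Darboux ball of $\mathbb{CP}^n$, it is not homotopic in $\mathrm{Symp}(\mathbb{CP}^n)$ to any map into $PU(n+1)$.*

*In particular, $PU(n+1)\to\mathrm{Ham}(\mathbb{CP}^n)$ is not a weak homotopy equivalence. Every sufficiently large $n$ is admissible for some $p$, and so are $n=6$, $n=22$, $28\le n\le30$ and $54\le n\le88$. For $n=6$ one can take $p=7$ and $d=16,28,40,\dots$.*

The third theorem reduces Chow's bound to zero.

**Theorem C.** *Let a compact connected semisimple group $G$ act with finite kernel on a coadjoint orbit $\mathcal O$. Then $\pi_*(G)\otimes\mathbb Q\to\pi_*(\mathrm{hAut}(\mathcal O))\otimes\mathbb Q$ is injective, where $\mathrm{hAut}$ denotes the homotopy self-equivalences. Hence $\pi_*(G)\otimes\mathbb Q\to\pi_*(\mathrm{Ham}(\mathcal O))\otimes\mathbb Q$ is injective.*

We do not settle the cases $n=3,4,5$, or whether these symplectomorphism groups are connected.

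**Method.** We take the commutator of the cotangent lift of a diffeomorphism of $\mathbb R^n$ with a map that is only formally symplectic. The h-principle for one subcritical isotropic sphere deforms this commutator to a genuine symplectomorphism. Adams operations detect the result.

Such commutators go back to Milnor, Munkres and [ABK]. Commutators with cotangent lifts appear in [DE], and a unitary Milnor–Munkres pairing appears in [CKS]. Propagating classes by composition in $\mathrm{Top}(n)/O(n)$ is an idea from [BL, CS]. Section 5.3 is a K-theoretic form of Bott's computation of Samelson products [Bo].

## 2. Conventions and quoted results

A compact family of compactly supported maps is understood to have a common compact support. A compact family of germs has a common domain. Parameter spaces, families and homotopies are pointed.

K-theory is complex and localized at the prime $p$ under discussion. A map $b$ from $X$ to $SO(n)$ or $U(n)$ clutches a bundle $\hat b$ over $\Sigma X$. We write $[\hat b]\in\tilde K(\Sigma X)$ for its reduced class, complexified if the bundle is real.

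We use five published results.

**(Q1) Subcritical h-principle** ([G2, §3.4]; [EM, Theorem 12.4.1], in its parametric form). Let $S$ be a closed manifold with $\dim S<n$. A *formal isotropic embedding* is a smooth embedding $\iota:S\to\mathbb R^{2n}$ together with a path of fibrewise injective linear maps $TS\to\mathbb R^{2n}$ from $d\iota$ to one with isotropic image. The inclusion of isotropic embeddings into formal isotropic embeddings is a weak homotopy equivalence.

**(Q2) Smoothing theory** (Morlet; see [BL], [KS, Essay V], [CSS]). Let $n\ge5$, and let $\mathrm{Top}(n)$ be the group of homeomorphisms of $\mathbb R^n$ fixing $0$. Then
$$\mathrm{Diff}_c(\mathbb R^n)\simeq\Omega^{n+1}(\mathrm{Top}(n)/O(n)).$$
Under this equivalence the derivative is the map from the homotopy fibre of $\Omega^nO(n)\to\Omega^n\mathrm{Top}(n)$ to $\Omega^nO(n)$. The map $\mathrm{Top}(n)/O(n)\to\mathrm{Top}/O$ is $(n+2)$-connected.

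**(Q3) Milnor's microbundles** [Mi, §§8–9]. If $s$ is even and $p\mid2^{s-1}-1$, the generator of $\pi_{2s}BO$ becomes divisible by $p$ in $\pi_{2s}B\mathrm{Top}$.

**(Q4) Adams maps** [CN]. For $m\ge3$ there is a map $P^{m+2p-2}\to P^m$ inducing an isomorphism in K-theory.

Let $s\ge2$ and $s'=s+k(p-1)$ with $k\ge0$. Composing Adams maps with the pinch map gives $q:P^{2s'-1}\to S^{2s-1}$ such that $(\Sigma q)^*$ maps $\tilde K(S^{2s})$ onto $\tilde K(P^{2s'})=\mathbb Z/p$. On both of these groups the Adams operations and $\gamma$-operations therefore satisfy
$$\psi^l=l^s,\qquad\gamma^s=\pm(s-1)!,\qquad\gamma^m=0\quad(m>s).\tag{2}$$
Also $\tilde K^1(P^{2s'})=0$.

**(Q5) Sullivan's orientation** ([Su, Ch. 6], [MM, Ch. 5]). Oriented topological Euclidean bundles have natural Thom classes in $KO[1/2]$. The Pontryagin character of this class is the ordinary Thom class times the inverse of the Hirzebruch class $L$.

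## 3. Making a commutator symplectic

Write $\mathbb R^{2n}=\mathbb R^n_x\times\mathbb R^n_\xi$, with $n\ge3$.

A *formal symplectomorphism* is a pair $(G,F)$. Here $G$ is a diffeomorphism, and $F_\tau$, $0\le\tau\le1$, is a path of continuous $GL_{2n}(\mathbb R)$-valued functions with $F_0=DG$ and with $F_1$ taking symplectic values. These pairs form a group under
$$(G,F)(G',F')=(GG',(F\circ G')F').$$
A symplectomorphism is given the constant path.

For $U\subset\mathbb R^{2n}$ open, let $\mathcal S(U)\subset\mathcal F(U)$ be the groups of genuine and of formal symplectomorphisms with compact support in $U$. Fix $R>3$ and put
$$A=\{|x|\le1,\ 1\le|\xi|\le R\},\qquad U=\mathbb R^{2n}\setminus A.$$

**Lemma 3.1.** *Let $Z$ be a finite complex. If a map $Z\to\mathcal F(U)$ is null-homotopic in $\mathcal F(\mathbb R^{2n})$, then it is homotopic in $\mathcal F(U)$ to a map into $\mathcal S(U)$.*

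*Proof.* The sphere $S=\{x=0,\ |\xi|=2\}\subset A$ is isotropic of dimension $n-1$. Let $\mathcal E$ be the space of germs along $S$ of symplectic embeddings into $\mathbb R^{2n}$. Let $\mathcal E^f$ be the space of formal germs, consisting of a germ of smooth embedding and a path $F$ as above.

Restriction to $S$ fibres $\mathcal E$ and $\mathcal E^f$ over the two spaces in (Q1). Both fibres are equivalent to the space of symplectic bundle maps on $T\mathbb R^{2n}|_S$ extending the given map on $TS$. This follows from the parametric Weinstein neighbourhood theorem for $\mathcal E$, and from the tubular neighbourhood theorem for $\mathcal E^f$. So (Q1) implies that $\mathcal E\to\mathcal E^f$ is a weak equivalence.

Isotopy extension gives a map of fibre sequences
$$\begin{array}{ccccc}
\mathcal S(\mathbb R^{2n}\setminus S)&\to&\mathcal S(\mathbb R^{2n})&\to&\mathcal E\\
\downarrow&&\downarrow&&\downarrow\simeq\\
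\mathcal F(\mathbb R^{2n}\setminus S)&\to&\mathcal F(\mathbb R^{2n})&\to&\mathcal E^f .
\end{array}$$
In the top row we use $H^1(S)=0$: isotopies of germs are Hamiltonian, and their Hamiltonians can be cut off.

The given map and its null-homotopy determine a map $Z\to\Omega\mathcal E^f\simeq\Omega\mathcal E$. Thus the given map is homotopic in $\mathcal F(\mathbb R^{2n}\setminus S)$ to a genuine family. By compactness this homotopy is supported outside a neighbourhood $O$ of $S$.

It remains to replace $O$ by $A$. Choose a compactly supported radial vector field on $\mathbb R^n_\xi$ that vanishes on $|\xi|=2$ and points towards that sphere on the rest of $1\le|\xi|\le R$. Let $h_t$ be its flow, and put
$$\rho_t(x,\xi)=(e^{-Ct}Dh_t(\xi)^{-T}x,\ h_t(\xi)).$$
These maps are conformally symplectic, so conjugation by them preserves both genuine and formal symplectomorphisms. For large $C$ we have $\rho_t(A)\subset A$ for all $t\ge0$, and $\rho_T(A)\subset O$ for some $T$.

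First deform the given family $G$ through $\rho_t^{-1}G\rho_t$, for $0\le t\le T$. Then follow the homotopy above, conjugated by $\rho_T$. Both stages are supported in $U$. ∎

The construction takes two inputs, parametrized by finite complexes $Y$ and $Z$.

**(a)** A family $\phi_y$ of diffeomorphisms of $\mathbb R^n$ supported in the open unit ball. Its cotangent lift is the symplectomorphism
$$\Phi_y(x,\xi)=(\phi_y(x),D\phi_y(x)^{-T}\xi).$$

**(b)** A family of smooth maps $a_z:\mathbb R^n\to SO(n)$, together with paths $F_{z,\tau}(\xi)$ in $SO(2n)$ from $\mathrm{diag}(a_z(\xi),1)$ to matrices $u_z(\xi)\in U(n)$. These data are trivial outside a compact subset of the open unit ball.

Let $\kappa:\mathbb R^{2n}\to\mathbb R^n$ be a smooth function of $|x|^2$ and $\xi$. Define
$$G^\kappa_z(x,\xi)=(a_z(\kappa(x,\xi))\,x,\ \xi).$$
This map preserves $|x|$ and $\xi$, so it is a diffeomorphism.

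Its derivative has the form $\mathrm{diag}(a_z\circ\kappa,1)(1+N)$. Since $a_z^{-1}da_z$ is skew-symmetric, $N$ takes values in $\{(v,0):v\perp x\}$. It also vanishes on this subspace, because $d\kappa$ does. Hence $N^2=0$. Scaling $N$ to zero and then following $F_{z,\tau}\circ\kappa$ makes $G_z^\kappa$ a formal symplectomorphism.

Write $G_z$ for the case $\kappa=\xi$.

**Theorem 3.2.** *The commutator $[\Phi_y,G_z]=\Phi_yG_z\Phi_y^{-1}G_z^{-1}$ has compact support. The resulting map $Y\wedge Z\to\mathcal F(\mathbb R^{2n})$ is homotopic to a map into $\mathrm{Symp}_c(\mathbb R^{2n})$.*

*Proof.* Choose $R>3$ larger than all the norms $\|D\phi_y^{\pm1}\|$, and let $\Pi=\{|x|\le1,\ |\xi|\le R\}$. On the invariant set $|x|>1$ the map $\Phi_y$ is the identity. On $\{|x|\le1,\ |\xi|>R\}$ both $G_z$ and $\Phi_yG_z\Phi_y^{-1}$ are the identity. So the commutator is supported in $\Pi$.

Define $j_y:U\to\mathbb R^{2n}$ to be $\Phi_y$ on $\{|x|\le1,\ |\xi|<1\}$ and the identity outside $\Pi$. It is smooth, because $\phi_y$ is the identity near $|x|=1$. It is injective, because $\Phi_y$ maps the first region into $\Pi$. Thus $j_y$ is a symplectic embedding. Conjugating by $j_y$ and extending by the identity gives a homomorphism
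$$(j_y)_*:\mathcal F(U)\to\mathcal F(\mathbb R^{2n})$$
that preserves genuine symplectomorphisms.

Choose a unit vector $e\in\mathbb R^n$ and a compactly supported function $\chi(|x|^2,\xi)$ equal to $1$ near $\Pi$. Put $\kappa=\chi\xi+(1-\chi)e$. Then $G_z^\kappa$ lies in $\mathcal F(U)$, preserves $\Pi$, and equals $G_z$ near $\Pi$. Consequently
$$[\Phi_y,G_z]=(j_y)_*(G_z^\kappa)\cdot(G_z^\kappa)^{-1},$$
since the two sides agree on $\Pi$ and both are the identity outside it.

Replacing $\chi$ by $t\chi$, $0\le t\le1$, shows that $G^\kappa$ is null-homotopic in $\mathcal F(\mathbb R^{2n})$. By Lemma 3.1 it is homotopic in $\mathcal F(U)$ to a genuine family $g_z$. The required map is $(y,z)\mapsto(j_y)_*(g_z)\,g_z^{-1}$. ∎

## 4. Diffeomorphisms with essential derivative

Given input (a), let $\beta_y(x)\in SO(n)$ be the orthogonal factor in the polar decomposition of $D\phi_y(x)$. We regard $\beta$ as a map $Y\wedge S^n\to SO(n)$, and put
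$$\Psi_y(x,\xi)=(\phi_y(x),\beta_y(x)\xi).$$
Polar decomposition deforms $\Phi$ to $\Psi$ through diffeomorphisms that are linear in $\xi$.

By (Q2), $\beta$ has a null-homotopy $b^t$ in $\mathrm{Top}(n)$. Combining it with the Alexander isotopy $\phi^t$ gives homeomorphisms
$$\Psi_y^t(x,\xi)=(\phi^t_y(x),\,b^t_y(x)(\xi)),\qquad\Psi^0=\mathrm{id},\quad\Psi^1=\Psi.\tag{3}$$
They are the identity for $|x|\ge1$, and they preserve $\{\xi=0\}$.

**Lemma 4.1.** *Let $s\ge4$ be even, $p\mid2^{s-1}-1$, and $n\ge2s-2$. Let $s'=s+k(p-1)$ satisfy $2s'-n-1\ge2$, and put $Y=P^{2s'-n-1}$. Then there is a family $\phi_y$ for which $[\hat\beta]\ne0$ in $\tilde K(P^{2s'})$.*

*Proof.* Compose the pinch map $P^{2s}\to S^{2s}$ with a generator of $\pi_{2s}BO$. The result is nonzero in $\tilde K(P^{2s})$. By (Q3) it is null in $B\mathrm{Top}$, so it lifts to $\mathrm{Top}/O$. Since $2s\le n+2$, it lifts further to $\mathrm{Top}(n)/O(n)$.

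Precompose this lift with $k$ Adams maps. This gives a map
$$\Sigma^{n+1}Y=P^{2s'}\to\mathrm{Top}(n)/O(n)$$
whose underlying vector bundle is still nonzero in K-theory. By (Q2) its adjoint is the required family. ∎

## 5. Proof of Theorem B

Assume (1). Let $r$ be the largest odd integer with $r\le n-1$. Since $p+2-s$ is odd and at most $n-1$, we have $r\ge p+2-s$. Put $t=r+s-p+1$. Then
$$r,s<p,\qquad n<p<r+s<2p,\qquad 3\le t<p.\tag{4}$$

### 5.1 The family and its derivative

Take $Y$ and $\phi$ from Lemma 4.1, with any $k\ge1$. Let $Z=S^{2r-1-n}$, a sphere of positive dimension.

Let $u:Z\wedge S^n\to U(n)$ represent twice a generator of $\pi_{2r-1}U(n)=\mathbb Z$. Since $r$ is odd and $r\le n-1$, the group $\pi_{2r-1}SO(2n)$ has order at most two. So $u$ is null-homotopic in $SO(2n)$, and this supplies input (b) with $a=1$. Theorem 3.2 yields
$$f:X=Y\wedge Z=P^d\to\mathrm{Symp}_c(\mathbb R^{2n}),\qquad d=2(r+s'-n-1).$$

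The diffeomorphism underlying $G_z$ is the identity. Hence $f$ is null-homotopic in $\mathrm{Diff}_c(\mathbb R^{2n})$.

The derivative $Df:X\wedge S^{2n}\to Sp(2n,\mathbb R)\simeq U(n)$ is homotopic to the endpoint of the formal path of the commutator. This endpoint is
$$\big((BuB^{-1})\circ\Theta^{-1}\big)\,u^{-1},\qquad B=D\Phi_y,\quad\Theta=\Phi_y,\quad u=u_z(\xi).$$
Deform $\Theta$ to the identity using polar decomposition and (3). Independently, deform $B(x,\xi)$ to $B(x,0)$ and then to $\mathrm{diag}(\beta_y(x),\beta_y(x))$. The expression stays compactly supported throughout.

Viewing $SO(n)$ inside $U(n)$, we conclude that $Df$ is homotopic to the Samelson product
$$\beta_y(x)\,u_z(\xi)\,\beta_y(x)^{-1}u_z(\xi)^{-1}.$$
Let $w:\Sigma X\wedge S^{2n}\to BU(n)$ be its adjoint. Up to sign, $w$ is the generalized Whitehead product of $\hat\beta\otimes\mathbb C$ on $P^{2s'}$ and $\hat u$ on $S^{2r}$.

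### 5.2 An identity in K-theory

For a polynomial $e=1+e_1T+e_2T^2+\cdots$ over a commutative ring, define the Newton sums $\sigma_N(e)$ by
$$\frac Te\frac{de}{dT}=\sum_{N\ge1}(-1)^{N-1}\sigma_N(e)T^N.$$
Suppose $\tilde e=e+\delta$, where $\delta$ has no constant term and has coefficients in a square-zero ideal. Writing $\tilde e=e(1+\delta/e)$ gives
$$\sigma_N(\tilde e)-\sigma_N(e)=(-1)^{N-1}N\,[T^N](\delta/e),\tag{5}$$
where $[T^N]$ extracts a coefficient. For a polynomial $H(v)=\sum_{N\ge1}H_Nv^N$, put $H[e]=\sum H_N\sigma_N(e)$.

Fix a primitive root $l$ modulo $p^2$. Define polynomials over $\mathbb Z_{(p)}$ by
$$\lambda(v)=\sum_{m=1}^{p-1}(-1)^{m-1}\frac{v^m}m,\qquad\Lambda=\lambda^t,\qquad Q(v)=\Lambda((1+v)^l-1)-l^t\Lambda(v).$$
Comparison with $\log(1+v)$ shows that
$$\lambda((1+v)^l-1)=l\lambda(v)+\frac{l-l^p}{p}v^p+O(v^{p+1}).$$
Hence $Q$ starts in degree $t+p-1=r+s$. Its coefficient in that degree is $t\,l^{t-1}(l-l^p)/p$, a unit in $\mathbb Z_{(p)}$.

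For $e$ with coefficients in the K-theory of a space, define
$$\Delta(e)=(\psi^l-l^t)\Lambda[e]-Q[e].$$
For a complex vector bundle $V$, put $e_V=\sum_m\gamma^m(V-\operatorname{rk}V)T^m$. If $V=\bigoplus L_i$ is a sum of line bundles, then $e_V=\prod(1+(L_i-1)T)$ and $H[e_V]=\sum H(L_i-1)$. The splitting principle therefore gives
$$\Delta(e_V)=0.\tag{6}$$

### 5.3 The identity fails on the mapping cone

Replace $BU(n)$ by a sufficiently large finite Grassmannian, and let $C$ be the mapping cone of $w$. There is an exact sequence
$$0\to J\to K(C)\to K(BU(n))\to0,\qquad J=\tilde K(P^{2r+2s'})=\mathbb Z/p.$$
On $J$ we have $\psi^l=l^{r+s}=l^t$.

Lift the polynomial $e_V$ of the universal bundle to a polynomial $\tilde e$ over $K(C)$, **of degree at most $n$** and with constant term $1$. By (6), $\Delta(\tilde e)\in J$.

**Lemma 5.1.** $\Delta(\tilde e)\ne0$.

*Proof.* Since $w$ is a Whitehead product, the map $P^{2s'}\vee S^{2r}\to BU(n)$ extends to a map $P^{2s'}\times S^{2r}\to C$ [Ar]. Pull back $\tilde e$ and compare it with
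$$e=e_{\hat\beta\otimes\mathbb C}\cdot e_{\hat u},$$
the polynomial of the direct sum of the two bundles.

The two polynomials agree on the wedge. So $\delta=\tilde e-e$ has coefficients in the ideal $\tilde K(P^{2s'}\wedge S^{2r})$. This ideal is annihilated by all reduced classes, so $\delta/e=\delta$. It is also annihilated by $\psi^l-l^t$. By (5) and (6),
$$\Delta(\tilde e)=\sum_{N\ge r+s}(-1)^NN\,Q_N\,\delta_N.$$

For $N\ge r+s>n$ we have $\delta_N=-e_N$. By (2), $e_N=0$ for $N>r+s$, and
$$e_{r+s}=\pm(r-1)!\,(s-1)!\,[\hat\beta][\hat u].$$
The product $[\hat\beta][\hat u]$ is nonzero. The coefficient $Q_{r+s}$ is a unit, and by (4) so are $r+s$, $(r-1)!$ and $(s-1)!$. ∎

### 5.4 The family survives in projective space

Put $M=\mathbb{CP}^n$, and let $\tau:M\to BU(n)$ classify $TM$. Rescale $f$ and its smooth null-homotopy into a Darboux ball. Suppose, for a contradiction, that $f$ is null-homotopic in $\mathrm{Symp}(M)$.

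*A map to $C$.* The smooth and the symplectic null-homotopies glue to a family $\Sigma X\to\mathrm{Diff}(M)$. Write it as $h:\Sigma X\times M\to M$.

Over the symplectic cone, the derivative identifies $h^*TM$ with $\mathrm{pr}^*TM$ as a symplectic bundle. Over the smooth cone, the Darboux trivialization identifies them over the ball, and the identity does so elsewhere. The two identifications differ over $X\times M$ by $Df$.

Thus, with a suitable direction of the suspension coordinate, $\tau\circ h$ is homotopic to
$$\Sigma X\times M\longrightarrow M\vee(\Sigma X\wedge S^{2n})\xrightarrow{\ \tau\vee w\ }BU(n).$$
The first map is induced by pinching off the ball.

Put $E=M\cup_h(\mathrm{Cone}(\Sigma X)\times M)$. Since $w$ is coned off in $C$, the map $\tau$ extends to a map $E\to C$. On quotients this induces, up to homotopy, the collapse
$$E/M\simeq\Sigma^2X\wedge M_+\longrightarrow\Sigma^2X\wedge S^{2n}=C/BU(n).$$

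*The K-theory of $E$.* There is an exact sequence
$$0\to I\to K(E)\to K(M)\to0,\qquad I=\tilde K(\Sigma^2X)\otimes K(M).$$
The ring $K(E)$ acts on $I$ through $K(M)$, so $I^2=0$. Also $pI=0$.

Since $E/M$ is $3$-connected, the hyperplane bundle extends to a line bundle $L$ on $E$. Put $\eta=L-1$, and let $\epsilon$ generate $\tilde K(\Sigma^2X)$. Then $I$ has $\mathbb F_p$-basis $\epsilon,\epsilon\eta,\dots,\epsilon\eta^n$. The ideal $J$ maps isomorphically onto the line spanned by $\epsilon\eta^n$.

Pull $\tilde e$ back to $E$. By Lemma 5.1,
$$0\ne\Delta(\tilde e)\in\ker(\psi^l-l^t:I\to I).\tag{7}$$

*The contradiction.* Let $e=(1+\eta T)^{n+1}$, the polynomial of $L^{\oplus(n+1)}$. It agrees with $\tilde e$ on $M$, because $TM\oplus\mathbb C\cong L^{\oplus(n+1)}|_M$. So $\delta=\tilde e-e$ has coefficients in $I$ and degree at most $n+1$.

Since $p\ge n+1$, the polynomial $(1+\eta T)^p$ acts as $1$ on $I[T]$. Therefore
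$$\delta/e=\delta\cdot(1+\eta T)^{p-n-1}$$
has degree at most $p$. But $Q$ starts in degree $r+s>p$, so (5) gives $Q[\tilde e]=Q[e]$. Using (6), we obtain
$$\Delta(\tilde e)=(\psi^l-l^t)(\Lambda[\tilde e]-\Lambda[e])\in(\psi^l-l^t)I.\tag{8}$$

The operator $\psi^l$ is diagonalizable on $I$. Indeed, $\epsilon$ is an eigenvector. On the span of $\epsilon\eta,\dots,\epsilon\eta^n$ the operator is triangular with diagonal entries $l^{t-n+1},\dots,l^t$, and these are distinct because $n\le p-1$.

So the kernel and the image of $\psi^l-l^t$ meet only in $0$. This contradicts (7) and (8). Hence $f$ is essential in $\mathrm{Symp}(M)$.

*Comparison with $PU(n+1)$.* Fix a unitary frame at a point outside the Darboux ball. Acting on it defines a map from $\mathrm{Symp}(M)$ to the symplectic frame bundle, and this map is constant on the family $f$. Its restriction to $PU(n+1)$ is a homotopy equivalence, because $PU(n+1)$ acts simply transitively on unitary frames. A map into $PU(n+1)$ homotopic to $f$ would therefore be null-homotopic, which is impossible.

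Since $X$ is connected and $M$ is simply connected, $f$ takes values in $\mathrm{Ham}(M)$.

### 5.5 Admissible dimensions

The following pairs satisfy (1).

| $(p,s)$ | $(7,4)$ | $(23,12)$ | $(31,6)$ | $(73,28)$ | $(89,34)$ |
|---|---|---|---|---|---|
| $n$ | $6$ | $22$ | $28$–$30$ | $54$–$72$ | $66$–$88$ |

For $n=6$ we have $r=5$ and $d=4+12k$ with $k\ge1$.

For large $n$, consider primes $p\equiv9\pmod{16}$ with $2^{(p-1)/8}\equiv1\pmod p$. Both conditions depend only on the Frobenius class of $p$ in $\mathbb Q(\zeta_{16},2^{1/8})$, and $73$ satisfies them. By Chebotarev's theorem these primes have positive natural density. So one of them lies in $(n,4n/3]$ for every sufficiently large $n$.

For this prime put $s=3(p-1)/8+1$. Then $s$ is even and $p\mid2^{s-1}-1$. Moreover,
$$p+3-s\le2s-2=3(p-1)/4\le n\le p-1.$$
So $n$ is admissible for $p$. This proves Theorem B. ∎

## 6. Proof of Theorem A

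In this section $p=7$. We first extract a topological invariant of vector bundles from (Q5).

**Lemma 6.1.** *Let $V,V'$ be real vector bundles over a simply connected finite complex that are isomorphic as topological microbundles. Then $x=(V-V')\otimes\mathbb C$ satisfies $\psi^2x=2x$ in $7$-local K-theory.*

*Proof.* Work in $KO_{(7)}$, with the stable Adams operations. For a Thom class $\mathfrak u$ of $V$, consider the unit $\psi^3\mathfrak u/\mathfrak u$. Call it $\theta(V)$ when $\mathfrak u$ is Sullivan's class, and $\rho^3(V)$ when $\mathfrak u$ is the Atiyah–Bott–Shapiro class. By (Q5) and the Kister–Mazur theorem, $\theta(V)=\theta(V')$.

The identity
$$\frac v{\tanh v}=\Big(\frac v{\sinh v}\Big)^2\,\frac{\sinh2v}{2v}$$
says that $L(V)=\hat A(2\psi^2V-\psi^4V)$. It follows that
$$\theta(V)=\rho^3(2\psi^2V-\psi^4V).$$
Indeed, it suffices to check this on oriented Grassmannians, where the Pontryagin character is injective on $KO_{(7)}$.

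On $\pi_{2s}$, for $s$ even, the map $\rho^3:BSO_{(7)}\to BSO^{\otimes}_{(7)}$ is multiplication by $(3^s-1)B_s/2s$, up to sign and powers of $2$. Here $B_s$ is the Bernoulli number. This number is a $7$-adic unit:

- If $6\nmid s$, then $3^s\not\equiv1\pmod 7$. By Kummer's congruence, $B_s/s$ is congruent to $1/12$ or $-1/120$.
- If $6\mid s$, then $v_7(3^s-1)=1+v_7(s)$. By von Staudt's theorem, $v_7(B_s)=-1$.

So $\rho^3$ is an equivalence, and $(2\psi^2-\psi^4)(V-V')=0$. Since $\psi^2$ is invertible at $7$, the lemma follows. ∎

Now let $n\ge7$, and let $i,j$ be as in Theorem A.

**Step 1: the family.** Take $Y=P^i$ and $\phi$ from Lemma 4.1, with $s=4$. Then $\Sigma^{n+1}Y=P^{2s'}$ with $s'\equiv4\pmod6$. Put $Z=P^j$, so that $\Sigma^{n+1}Z=P^{12m}$ for some $m\ge1$.

The space $SO/SO(7)$ is $14$-connected after inverting $2$. So there is a map $g_0:S^{11}\to SO(7)\subset SO(n)$ such that $[\hat g_0]$ generates $\tilde K(S^{12})$. With $q$ as in Section 2, put
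$$g=g_0\circ q:Z\wedge S^n\to SO(n).$$

Let $R_\tau$ be the rotation by $\pi\tau/2$ in each $(x_k,\xi_k)$-plane. The path
$$\mathrm{diag}(g,1)\,R_\tau\,\mathrm{diag}(g,1)\,R_\tau^{-1}$$
joins $\mathrm{diag}(g^2,1)$ to $\mathrm{diag}(g,g)\in U(n)$. This is input (b), with $a=g^2$.

Theorem 3.2 gives a map $Y\wedge Z\to\mathrm{Symp}_c(\mathbb R^{2n})$. In $\mathrm{Diff}_c(\mathbb R^{2n})$ it is homotopic to
$$f_{y,z}=[\Psi_y,G_z],\qquad G_z(x,\xi)=(g_z(\xi)^2x,\ \xi).$$
Suppose, for a contradiction, that there is a homotopy $f^\tau$ in $\mathrm{Diff}_c(\mathbb R^{2n})$ with $f^0=\mathrm{id}$ and $f^1=f$.

**Step 2: two homeomorphic bundles.** The maps $G_z$ and $\Psi_y$ extend smoothly to $W=S^n_x\times S^n_\xi$. The homeomorphisms $\Psi^t_y$ of (3) extend continuously.

Let $E_Z\to\Sigma Z$ be the $W$-bundle obtained from $Z\times[0,1]\times W$ by the identifications
$$(z,0,w)\sim w,\qquad(z,1,w)\sim G_z^{-1}w,\qquad(*,\tau,w)\sim w.$$
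The diffeomorphisms
$$H_{y,z,\tau}=(f^\tau_{y,z})^{-1}\Psi_y$$
equal $\Psi_y$ when $\tau=0$ or $z=*$, and equal $G_z\Psi_yG_z^{-1}$ when $\tau=1$. So they define a family $H_y$ of fibrewise diffeomorphisms of $E_Z$. Clutching with $H$ gives a smooth $W$-bundle $E\to\Sigma Y\times\Sigma Z$.

The commutators $[\Psi^t,G]$ are compactly supported in $\mathbb R^{2n}$. By the Alexander trick, the group of compactly supported homeomorphisms of $\mathbb R^{2n}$ is weakly contractible. So there is a two-parameter family $f^{t,\tau}$ in this group with
$$f^{t,0}=f^{0,\tau}=\mathrm{id},\qquad f^{t,1}=[\Psi^t,G],\qquad f^{1,\tau}=f^\tau.$$
Then $(f^{t,\tau})^{-1}\Psi^t$ is a null-homotopy of $H$ through fibrewise homeomorphisms. It identifies $E$ with $\Sigma Y\times E_Z$ as a topological $W$-bundle.

Let $V\in\tilde K(\Sigma Y\wedge(E_Z)_+)$ be the complexified difference of the vertical tangent bundles of $E$ and of $\Sigma Y\times E_Z$. By Lemma 6.1,
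$$\psi^2V=2V.\tag{9}$$

Over the base point of $\Sigma Z$, the identification is given by $\Psi^t$, which preserves $\{\xi=0\}$. Along this sphere, the clutching function of the vertical tangent bundle of $E$ is $D\Psi=\mathrm{diag}(D\phi,\beta)$. So $V$ restricts on $\Sigma Y\times S^n_x\times\{0\}$ to $\pm2[\hat\beta]$, which is nonzero.

**Step 3: the contradiction.** The space $E_Z$ is the fibrewise one-point compactification of a rank $n$ vector bundle over $B=\Sigma Z\times S^n_\xi$. This bundle is pulled back along $B\to P^{12m}\to S^{12}$ from a bundle $\alpha$ with $[\alpha]=\pm2[\hat g_0]$.

The K-theory Thom class of $\alpha$ has Chern character $\big(1+\frac{B_6}{12}\mathrm{ch}[\alpha]\big)$ times the ordinary Thom class. Since $B_6=1/42$, the stable operation $\psi^2$ multiplies this Thom class by
$$1+(2^6-1)\frac{B_6}{12}[\alpha]=1+\frac18[\alpha].$$
So the pulled-back Thom class $\mathfrak u$ satisfies $\psi^2\mathfrak u=(1+c)\mathfrak u$, where $c$ generates $\tilde K(P^{12m})\subset K(B)$.

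By the Thom isomorphism, write $V=V_0+\mathfrak uV_1$ with $V_0,V_1\in\tilde K^*(\Sigma Y\wedge B_+)$. Equation (9) gives
$$(1+c)\,\psi^2V_1=2V_1.\tag{10}$$

The stable splitting
$$B_+\simeq S^0\vee\Sigma Z\vee S^n\vee P^{12m}$$
decomposes $V_1$, which has degree $-n$, compatibly with $\psi^2$. Its first and last components are
$$v\in\tilde K(P^{2s'}),\qquad v'\in\tilde K(P^{2s'}\wedge P^{12m}).$$
By Step 2, $v=\pm2[\hat\beta]\ne0$. Multiplication by $c$ kills every component except the first, because $\Sigma Z$ and $S^n$ are suspensions. So the last component of (10) reads
$$c\,\psi^2v+\psi^2v'=2v'.$$

By the Künneth theorem, $\tilde K(P^{2s'}\wedge P^{12m})=\mathbb Z/7$ is generated by $cv$. By (2), $\psi^2v=2^4v=2v$ and $\psi^2c=2^6c=c$. Hence $\psi^2v'=2v'$, and the equation becomes $2cv=0$. This is a contradiction, so $f$ is essential in $\mathrm{Diff}_c(\mathbb R^{2n})$.

**Step 4: homotopy groups.** Apart from the base point, $P^i\wedge P^j$ has cells only in dimensions $i+j-2$, $i+j-1$ and $i+j$. So $\mathrm{Symp}_c(\mathbb R^{2n})$ has a nonzero homotopy group in one of these degrees. The sum $i+j$ can be arbitrarily large. Choosing $2\le i,j\le13$ gives $i+j\le22$, since $j\equiv i+4\pmod{12}$.

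For $n=6$, use the essential maps from $P^{16},P^{28},\dots$ given by Theorem B. ∎

## 7. Proof of Theorem C

We use gradients of invariant polynomials to move any kernel element to $\pi_3$. There Reznikov's positivity argument [Re] rules it out.

Write $\mathcal O=G/L$. Use real cohomology, and halve all degrees. Put
$$\mathcal R=H^*(BG)=\mathbb R[\mathfrak t]^W,\qquad\mathcal A=H^*(BL)=\mathbb R[\mathfrak t]^{W_L},\qquad\mathcal H=H^*(\mathcal O)=\mathcal A/\mathcal R_+\mathcal A.$$
The ring $\mathcal A$ is free over $\mathcal R$. Let $Q_1,\dots,Q_m$ be the squared norms on the simple factors of $\mathfrak g$, for an invariant metric. They form a basis of the degree $2$ part of $\mathcal R$.

Suppose the theorem fails. Then some element of infinite order in $\pi_{2d}(BG)$ gives a fibre-homotopically trivial $\mathcal O$-bundle over $S^{2d}$. Its total space has cohomology $\mathcal H[\epsilon]$, with $\epsilon^2=0$.

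The map from $\mathcal A$ to this ring has the form $a\mapsto\bar a+\epsilon Da$, where $D:\mathcal A\to\mathcal H$ is a derivation of degree $-d$. On $\mathcal R$ the derivation $D$ takes scalar values and is nonzero. Since $\mathcal R$ is generated by invariants of the simple factors, there is an invariant $f$ of degree $d$, belonging say to the $i$th factor, with $Df\ne0$.

The gradient $\nabla f:a\mapsto\langle df,da\rangle$ is a derivation preserving $\mathcal A$. It maps $\mathcal R$ into $\mathcal R_+$, because $\mathcal R$ has no linear elements. Hence it also acts on $\mathcal H$. The commutator
$$D'=D\circ\nabla f-\nabla f\circ D:\mathcal A\to\mathcal H$$
is a derivation of degree $-2$ that takes scalar values on $\mathcal R$. Euler's identity gives
$$D'Q_j=2d\,\delta_{ij}\,Df.\tag{11}$$

Make $\mathbb R[\epsilon]$ an $\mathcal R$-algebra by $g\mapsto g(0)+\epsilon D'g$. The map $a\mapsto\bar a+\epsilon D'a$ induces a ring homomorphism
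$$\mathcal A\otimes_{\mathcal R}\mathbb R[\epsilon]\to\mathcal H[\epsilon].$$
It is an isomorphism, being a map of free $\mathbb R[\epsilon]$-modules that is an isomorphism modulo $\epsilon$.

Let $\lambda\in\mathcal A$ be the equivariant class of the symplectic form $\omega$, with moment map $\mu$, and let $\dim\mathcal O=2N$. For degree reasons $D'\lambda=0$. So $\lambda^{N+2}$ vanishes in $\mathcal A\otimes_{\mathcal R}\mathbb R[\epsilon]$. Fibre integration $\pi_!:\mathcal A\to\mathcal R$ is $\mathcal R$-linear, and therefore
$$D'(\pi_!\lambda^{N+2})=0.$$

On the other hand, $\pi_!\lambda^{N+2}$ is the quadratic form
$$X\longmapsto\binom{N+2}{2}\int_{\mathcal O}\langle\mu,X\rangle^2\,\omega^N.$$
It is positive definite, because the action has finite kernel. Thus it equals $\sum a_jQ_j$ with every $a_j>0$. By (11), its image under $D'$ is $2d\,a_i\,Df\ne0$. This contradiction proves the theorem. ∎

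## References

[ABK] P. Antonelli, D. Burghelea, P. Kahn, *The non-finite homotopy type of some diffeomorphism groups*, Topology 11 (1972).

[Ar] M. Arkowitz, *The generalized Whitehead product*, Pacific J. Math. 12 (1962).

[Bo] R. Bott, *A note on the Samelson product in the classical groups*, Comment. Math. Helv. 34 (1960).

[BL] D. Burghelea, R. Lashof, *The homotopy type of the space of diffeomorphisms I, II*, Trans. Amer. Math. Soc. 196 (1974).

[CKS] R. Casals, A. Keating, I. Smith, *Symplectomorphisms of exotic discs*, arXiv:1703.05403.

[Ch] C. H. Chow, *Quantum characteristic classes, moment correspondences and the Hamiltonian groups of coadjoint orbits*, arXiv:2107.08576.

[CN] F. Cohen, J. Neisendorfer, *Note on desuspending the Adams map*, Math. Proc. Cambridge Philos. Soc. 99 (1986).

[CS] D. Crowley, T. Schick, *The Gromoll filtration, KO-characteristic classes and metrics of positive scalar curvature*, Geom. Topol. 17 (2013).

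[CSS] D. Crowley, T. Schick, W. Steimle, *The derivative map for diffeomorphism of disks: an example*, arXiv:2012.13634.

[DE] G. Dimitroglou Rizell, J. D. Evans, *Exotic spheres and the topology of symplectomorphism groups*, arXiv:1407.3173.

[DU] D. Drobnjak, I. Uljarević, *Exotic symplectomorphisms and contact circle actions*, arXiv:2004.10828.

[EM] Y. Eliashberg, N. Mishachev, *Introduction to the h-Principle*, Amer. Math. Soc., 2002.

[GKT] Ś. Gal, J. Kędra, A. Tralle, *On the algebraic independence of Hamiltonian characteristic classes*, arXiv:1005.2038.

[G1] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[G2] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[HT] B. Hajduk, A. Tralle, *Exotic smooth structures and symplectic forms on closed manifolds*, arXiv:math/0612586.

[KM] J. Kędra, D. McDuff, *Homotopy properties of Hamiltonian group actions*, Geom. Topol. 9 (2005).

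[KS] R. Kirby, L. Siebenmann, *Foundational Essays on Topological Manifolds, Smoothings, and Triangulations*, Princeton, 1977.

[MM] I. Madsen, R. J. Milgram, *The Classifying Spaces for Surgery and Cobordism of Manifolds*, Princeton, 1979.

[Mi] J. Milnor, *Microbundles, Part I*, Topology 3, Suppl. 1 (1964).

[Re] A. Reznikov, *Characteristic classes in symplectic topology*, Selecta Math. 3 (1997).

[Su] D. Sullivan, *Geometric Topology: Localization, Periodicity and Galois Symmetry*, Springer, 2005.
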